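\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=25mm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bG}{\mathbf G}
\newcommand{\wbG}{\widetilde{\mathbf G}}
\newcommand{\wbH}{\widetilde{\mathbf H}}
\newcommand{\wG}{\widetilde G}
\newcommand{\wchi}{\widetilde\chi}
\newcommand{\bC}{\mathbf C}
\newcommand{\bK}{\mathbf K}
\newcommand{\bT}{\mathbf T}
\newcommand{\bX}{\mathbf X}
\newcommand{\EE}{\mathbb E}
\newcommand{\FF}{\mathbb F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
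\newcommand{\cY}{\mathcal Y}
\newcommand{\Ai}{A(\infty)}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\inv}{^{-1}}
\newcommand{\spa}[1]{\langle #1\rangle}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Uch}{Uch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\CSO}{CSO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Cent}{C}
\DeclareMathOperator{\Z}{Z}

\title{Extensions of characters of groups of Lie type\\ via commuting triples}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Sp\"ath's theorem that the finite quasi-simple groups of Lie type satisfy Condition $\Ai$. This condition describes how automorphisms act on the irreducible characters and asserts that suitable characters extend. We express the obstruction by a family of roots of unity, and show that they all equal $1$ by counting commuting triples. After a change of basis in $\ZZ^3$ the count involves a single graph automorphism. For spin groups it then comes down to a remark on centralizers in orthogonal groups. The proof covers all types, has no induction on the rank, and uses no previously known case of $\Ai$.
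\end{abstract}

{\small\tableofcontents}

\section{Introduction}

To verify the inductive conditions for the McKay conjecture and its relatives, one has to know how the automorphisms of a quasi-simple group permute its irreducible characters, and which of these characters extend. For groups of Lie type the required statement was isolated by Sp\"ath \cite[Thm~2.12(v)]{Sp12} and is now called Condition $\Ai$. The aim of this paper is to give a simple proof of it.

Let $\bG$ be a simple simply connected algebraic group with a Steinberg endomorphism $F$, and let $G=\bG^F$. A regular embedding $\bG\leq\wbG$ provides a group $\wG=\wbG^F$ that induces the diagonal automorphisms of $G$. We write $E(G)$ for the group of field and graph automorphisms, see \ref{groups}. The following is Theorem~A of \cite{Sp25}.

\begin{theo}[Condition $\Ai$]\label{thmA}
Let $G=\bG^F$ be quasi-simple. Then the $\wG$-orbits in $\Irr(G)$ have an $E(G)$-stable set of representatives $\mathbb T$ such that each $\chi\in\mathbb T$ extends to $G\rtimes E(G)_\chi$.
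\end{theo}

Cabanes and Sp\"ath proved this in types $\mathrm A$ and $^2\mathrm A$ with generalized Gelfand--Graev representations \cite{CS17a}, and in types $\mathrm C$, $\mathrm B$ and $\mathrm E$ by counting arguments \cite{CS17b,CS19}. Types $\mathrm D$ and $^2\mathrm D$ took much more work. In \cite{Sp23}, Harish-Chandra theory and Malle's results on cuspidal characters \cite{Ma17} give the statement on stabilizers in untwisted type, under a hypothesis on smaller ranks. In \cite{Sp25} the induction on the rank is completed by locating the invariant characters that do not extend. This relies on a study of the disconnected centralizers in the dual group \cite{CS24}.

Theorem~\ref{thmA} leads to an equivariant Jordan decomposition of characters \cite[Thm~B]{Sp25}. It also enters the proof of the McKay conjecture \cite{CS26} and of its own analogue for Brauer characters \cite{FW26}. Canonical forms of the Jordan decomposition have been obtained by geometric methods in \cite{LY20,So25} and by generalized Gelfand--Graev representations in \cite{AM26}. None of these is needed here.

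We now describe the proof. Let $L=\Irr(\wG/G)$. The group $L\rtimes E(G)$ acts on the group algebra of $\wG$, so the stabilizer of any $\wchi\in\Irr(\wG)$ acts projectively on a module affording $\wchi$. If this action can be made linear, then the fixed points of $L_{\wchi}$ afford the character that Theorem~\ref{thmA} asks for. The main task is to show that for commuting elements $x,y$ of the stabilizer, the commutator $\eps_{\wchi}(x,y)\in\CC^\times$ of the corresponding operators is $1$.

Fix commuting field-graph automorphisms $\si,\tau$, and consider all these roots of unity with $x\in L\si$ and $y\in L\tau$. Let $T(F,\si,\tau)$ be their sum and $N(F,\si,\tau)$ their number, both divided by $|L|$. We have to prove $T=N$. Two observations do this.
\begin{itemize}
\item Both $T$ and $N$ count commuting triples lying over $(F,\si,\tau)$. By Lang's theorem they depend only on the homomorphism defined on $\ZZ^3$ by this triple, and not on a basis of $\ZZ^3$. So we may replace $(F,\si,\tau)$ by $(F',\kappa,1)$, where $\kappa$ is a graph automorphism and $F'$ is a convenient Frobenius endomorphism.
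\item For $(F',\kappa,1)$ it suffices to find a $\kappa$-invariant character in each $\kappa$-stable orbit. In type $\mathrm D$ this is possible because, in even dimension, every isometry commutes either with an isometry of determinant $-1$ or with a proper similitude of non-square multiplier.
\end{itemize}
The groups $\SL_n(q)$ are treated by a short direct argument.

The closest earlier work is \cite{CS19}. Its descent equalities combine Shintani descent \cite{Sh76} with the genericity of unipotent characters, and our first observation is a version of this idea for three commuting maps. The special case $T(F_0^m,F_0,\kappa)=T(F_0,\kappa,1)$ is the trace computation of \cite[Thm~3.8]{CS19} and \cite[Sect.~6.2]{Sp25}. The new point is to sum over all twists by $L$ and to compare with $N$, so that no individual character has to be examined. Weighted counts of commuting triples are familiar from Dijkgraaf--Witten theory \cite{DW90}. The role of Jordan blocks of odd size in the second observation is classical, see \cite{Wa63} and \cite[3.15]{Lu08}. Lemma~\ref{bog} is due to Bogomolov \cite{Bo88}.

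\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{sec2} fixes notation and states the three results on characters of $\wG$ that we use, all of which are also used in \cite{Sp25}. Section~\ref{sec3} introduces $T$ and $N$ and proves their invariance. Section~\ref{sec4} deals with $\SL_n(q)$ and with graph automorphisms. Theorem~\ref{thmA} is proved in Section~\ref{sec5}.

\section{Notation and known results}\label{sec2}

Groups act on the left. We write $M^X$ for the set of fixed points of $X$ on $M$, and $X_m$ for the stabilizer of $m\in M$. An automorphism $\si$ acts on characters by $\si.\chi=\chi\circ\si\inv$. If $\si$ acts on an abelian group $Z$, then $[Z,\si]=\{z\si(z)\inv\mid z\in Z\}$.

\subsection{Groups of Lie type and their automorphisms}\label{groups}

Let $\bG$ be simple and simply connected over an algebraic closure $\FF$ of $\FF_p$, with center $Z$. Fix a pinning, with maximal torus $\bT$. It defines a split Frobenius endomorphism $F_p$ and a group $\Gamma$ of graph automorphisms, which has order at most $2$ or is isomorphic to $\mathfrak S_3$. Let
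\[\EE=\spa{F_p}\times\Gamma\cong\ZZ\times\Gamma,\]
a group of automorphisms of the abstract group $\bG$, and let $\deg\colon\EE\to\ZZ$ be the first projection. The elements of positive degree are Frobenius endomorphisms. We fix a regular embedding $\bG\leq\wbG$ to which the action of $\EE$ extends, for instance the central product of $\bG$ and $\bT$ over $Z$, see \cite[Sect.~1.7]{GM20}.

For $F\in\EE$ of positive degree we set
\[G=\bG^F,\qquad \wG=\wbG^F,\qquad L=\Irr(\wG/G),\qquad E(G)=\EE^F/\spa F,\]
where $\EE^F$ is the centralizer of $F$ in $\EE$. We will vary $F$, and we do not require $G$ to be quasi-simple. When it is, $E(G)$ is the usual group of field and graph automorphisms \cite[Sect.~2.5]{GLS98}. Lang's theorem gives an $\EE^F$-equivariant isomorphism
\begin{equation}\label{diag}
\wG/G\Z(\wbG)^F\xrightarrow{\ \sim\ } Z/[Z,F].
\end{equation}
It sends the class of $gz$, with $g\in\bG$ and $z\in\Z(\wbG)$, to that of $g\inv F(g)$. In particular the $\wG$-orbits in $\Irr(G)$ are the orbits of $Z/[Z,F]$, and do not depend on the choice of $\wbG$.

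This setting leaves out the Suzuki and Ree groups, and the exceptional graph automorphisms in types $\mathrm B_2$, $\mathrm F_4$ and $\mathrm G_2$. In those cases $Z=1$ and the field and graph automorphisms form a cyclic group, so Theorem~\ref{thmA} holds by \cite[Cor.~11.22]{Is76}.

\begin{lem}\label{F1}
If $\bG$ is not of type $\mathrm A$, then some $F_1\in F_p\Gamma$ is central in $\EE$ and acts trivially on $Z$.
\end{lem}
\begin{proof}
The $p'$-group $Z$ lies in $\bT$, so $F_p$ acts on it by $z\mapsto z^p$. If $Z$ has exponent at most $2$, take $F_1=F_p$. Otherwise $Z$ is cyclic of order $4$ (type $\mathrm D_l$, $l$ odd) or $3$ (type $\mathrm E_6$), and $\Gamma$ is generated by an involution $\gamma$ inverting $Z$. Then $F_p$ or $F_p\gamma$ will do.
\end{proof}

We fix such an $F_1$, and put $F_1=F_p$ in type $\mathrm A$. In all cases $\EE=\spa{F_1}\times\Gamma$.

\subsection{Condition $\Ai$, one orbit at a time}

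To prove Theorem~\ref{thmA} it is enough to show:
\begin{equation}\label{star}
\text{every $\wG$-orbit $\cO\subseteq\Irr(G)$ contains a character that extends to $G\rtimes E(G)_\cO$.}\tag{$*$}
\end{equation}
Indeed, the stabilizer in $E(G)$ of such a character is exactly $E(G)_\cO$. Choose one $\cO$ in each $E(G)$-orbit of $\wG$-orbits, choose a character in it as in \eqref{star}, and let $\mathbb T$ consist of the $E(G)$-conjugates of the chosen characters.

\subsection{Characters of $\wG$}

The group $L$ acts on $\Irr(\wG)$ by multiplication. By Clifford theory, restriction induces an $\EE^F$-equivariant bijection between the $L$-orbits in $\Irr(\wG)$ and the $\wG$-orbits in $\Irr(G)$.

\begin{thm}[Lusztig {\cite[\S\S9--10]{Lu88}, \cite[Thm~15.11]{CE04}}]\label{multfree}
Every $\wchi\in\Irr(\wG)$ restricts to $G$ without multiplicities. Hence $L_{\wchi}=\Irr(\wG/\wG_\chi)$ for each irreducible constituent $\chi$ of the restriction.
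\end{thm}

Let $\wbH$ be a pinned group dual to $\wbG$. We let $\si\in\EE$ act on $\wbH$ as the inverse of its dual $\si^*$, which gives a left action of $\EE$. The kernel $\bK$ of the map dual to $\bG\leq\wbG$ is an $\EE$-stable central torus of $\wbH$, and duality identifies $\bK^F$ with $L$, compatibly with $\EE^F$. As $\Z(\wbG)$ is connected, the centralizer $\bC_s$ of any semisimple $s\in\wbH$ is connected. We write $\Uch$ for the set of unipotent characters.

\begin{thm}[Lusztig, Digne--Michel {\cite[Thm~7.1]{DM90}}, {\cite[Thm~3.1]{CS13}}]\label{jordan}
There is a bijection $(s,\phi)\mapsto\wchi_{s,\phi}$ onto $\Irr(\wG)$ from the set of $\wbH^F$-classes of pairs with $s\in\wbH^F$ semisimple and $\phi\in\Uch(\bC_s^F)$, such that
\[z.\wchi_{s,\phi}=\wchi_{zs,\phi}\quad\text{and}\quad\si.\wchi_{s,\phi}=\wchi_{\si(s),\si.\phi}\qquad\text{for }z\in\bK^F=L,\ \si\in\EE^F.\]
\end{thm}

The third result is read off from Lusztig's classification of unipotent characters.

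\begin{prop}[{\cite[Prop.~3.4]{CS19}}]\label{generic}
For each Dynkin diagram $\Delta$, not necessarily connected, there is a finite $\Aut(\Delta)$-set $U(\Delta)$ with the following property. If $\bC$ is a connected reductive group with diagram $\Delta$ and Frobenius endomorphism $F$, then there is a bijection $\Uch(\bC^F)\to U(\Delta)^F$ that is equivariant for all algebraic automorphisms and all Frobenius endomorphisms of $\bC$ commuting with $F$. These maps act on $U(\Delta)$ through their action on $\Delta$.
\end{prop}

Together, the last two statements say that one set parametrizes $\Irr(\wbG^F)$ for all $F$ at once.

\begin{cor}\label{J}
There is a $(\bK\rtimes\EE)$-set $\cJ$ such that, for every $F\in\EE$ of positive degree, $\Irr(\wG)$ and $\cJ^F$ are isomorphic as $(L\rtimes\EE^F)$-sets.
\end{cor}
\begin{proof}
Let $\Delta_s$ be the Dynkin diagram of $\bC_s$. Consider the pairs $(s,u)$ with $s\in\wbH$ semisimple and $u\in U(\Delta_s)$. The group $(\wbH\times\bK)\rtimes\EE$ acts on them: $\wbH$ by conjugation, $\EE$ by transport of structure, and $z\in\bK$ by $(s,u)\mapsto(zs,u)$. Let $\cJ$ be the set of $\wbH$-orbits of pairs.

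Since $\bC_s$ is connected, it acts trivially on $\Delta_s$, and by Lang's theorem the $F$-fixed points of an $F$-stable semisimple class form one $\wbH^F$-class. So $\cJ^F$ is the set of $\wbH^F$-orbits of pairs $(s,u)$ with $s\in\wbH^F$ and $u\in U(\Delta_s)^F$. Choose one $s$ in each orbit of $(\wbH^F\times\bK^F)\rtimes\EE^F$ on the semisimple elements of $\wbH^F$. Proposition~\ref{generic} gives a bijection $\Uch(\bC_s^F)\to U(\Delta_s)^F$ that is equivariant for the stabilizer of $s$, and we transport it along the orbit. Now apply Theorem~\ref{jordan}.
\end{proof}

\section{Counting commuting triples}\label{sec3}

In this section we attach two numbers $T$ and $N$ to a commuting triple in $\EE$. We show that they are invariant under a change of basis, and that they differ only by the commutators we want to control.

\subsection{Change of basis}

\begin{defi}\label{defTN}
A triple $(F,\si,\tau)$ of pairwise commuting elements of $\EE$ is \emph{admissible} if $\deg F>0$. Two triples are \emph{equivalent} if they are the images of two bases of $\ZZ^3$ under one homomorphism $\ZZ^3\to\EE$. For an admissible triple, with $G$, $\wG$ and $L$ attached to $F$, set
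\begin{align*}
T(F,\si,\tau)&=\frac1{|G|}\,\bigl|\{(x,y)\in G\si\times G\tau\mid xy=yx\}\bigr|,\\
N(F,\si,\tau)&=\frac1{|L|}\sum_{\substack{(x,y)\in L\si\times L\tau\\ xy=yx}}\bigl|\Irr(\wG)^{\spa{x,y}}\bigr|.
\end{align*}
The cosets are taken in $G\rtimes\EE^F$ and in $L\rtimes\EE^F$ respectively.
\end{defi}

\begin{prop}\label{invariance}
Each of $T$ and $N$ takes the same value on equivalent admissible triples.
\end{prop}
\begin{proof}
Let $(\bX,\cY)$ be either $(\bG,\text{a point})$ or $(\bK,\cJ)$, so that $\cY$ is an $(\bX\rtimes\EE)$-set. Then $T(F,\si,\tau)$, respectively $N(F,\si,\tau)$ by Corollary~\ref{J}, is equal to
\begin{equation}\label{mass1}
\frac1{|\bX^F|}\sum_{\substack{(x,y)\in\bX^F\si\times\bX^F\tau\\ xy=yx}}\bigl|\cY^{\spa{F,x,y}}\bigr|.
\end{equation}
Let $\rho\colon\ZZ^3\to\EE$ send a basis $(e_1,e_2,e_3)$ to $(F,\si,\tau)$. Let $\mathcal R$ be the set of homomorphisms $\theta\colon\ZZ^3\to\bX\rtimes\EE$ lifting $\rho$, with $\bX$ acting by conjugation. The pairs $(x,y)$ in \eqref{mass1} correspond to the $\theta\in\mathcal R$ with $\theta(e_1)=F$.

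The group $\bX$ is connected, and $F$ or $F\inv$ acts on it as a Frobenius endomorphism. By Lang's theorem the coset $\bX F$ is a single $\bX$-conjugacy class, and the centralizer of $F$ in $\bX$ is $\bX^F$. Hence each $\bX$-orbit in $\mathcal R$ meets $\{\theta\mid\theta(e_1)=F\}$ in exactly one $\bX^F$-orbit, and the stabilizers of its elements lie in $\bX^F$. Therefore \eqref{mass1} equals
\[\sum_{\theta\in\mathcal R/\bX}\frac{|\cY^{\theta(\ZZ^3)}|}{|\bX_\theta|},\]
an expression that does not involve the basis.
\end{proof}

\subsection{A trace formula}\label{trace}

Fix $F\in\EE$ of positive degree. The group $L\rtimes\EE^F$ acts on the algebra $\CC\wG$, where $b\in L$ sends $g\in\wG$ to $b(g)\inv g$. The induced action on $\Irr(\wG)$ is the one considered above.

Let $\varrho\colon\CC\wG\to\End(V)$ afford $\wchi\in\Irr(\wG)$. For each $x\in L\rtimes\EE^F$ fixing $\wchi$ there is $\pi(x)\in\GL(V)$, unique up to a scalar, with
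\begin{equation}\label{pi}
\pi(x)\varrho(a)\pi(x)\inv=\varrho(x(a))\qquad\text{for all }a\in\CC\wG.
\end{equation}
Thus $\pi$ is a projective representation of the stabilizer of $\wchi$. If $x$ and $y$ fix $\wchi$ and commute, then
\[\pi(y)\pi(x)\pi(y)\inv=\eps_{\wchi}(x,y)\,\pi(x)\]
for a scalar $\eps_{\wchi}(x,y)$. Taking determinants shows that it is a root of unity.

\begin{prop}\label{formula}
For every admissible triple $(F,\si,\tau)$ we have
\[T(F,\si,\tau)=\frac1{|L|}\sum_{\substack{(x,y)\in L\si\times L\tau\\ xy=yx}}\ \ \sum_{\wchi\in\Irr(\wG)^{\spa{x,y}}}\eps_{\wchi}(x,y).\]
\end{prop}
\begin{proof}
For $x\in L\si$ define an operator on $\CC\wG$ by $P_x(a)=|\wG|\inv\sum_{u\in\wG}x(u)au\inv$. Let $u\in\wG$ act on $\CC\wG$ by $a\mapsto\si(u)au\inv$. Then $P_{b\si}$ is the projection onto the isotypic component of the linear character $b\circ\si$. So the $P_x$ are pairwise orthogonal idempotents. We compute
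\[\Sigma=\sum_{x\in L\si}\sum_{y\in L\tau}\Tr(yP_x)\]
in two ways.

For $y\in L\tau$ we have $yxy\inv\in L\si$ and $yP_x=P_{yxy\inv}\,y$. If $x$ and $y$ do not commute, then $\Tr(yP_x)=\Tr(P_xyP_x)=0$. If they commute, then $\Tr(yP_x)$ is the trace of $y$ on the image of $P_x$, which is
\[\{a\in\CC\wG\mid x(u)a=au\text{ for all }u\in\wG\}.\]
Decompose $\CC\wG$ into matrix algebras. By Schur's lemma this image is a direct sum of lines, one for each $x$-fixed $\wchi$, spanned by the corresponding $\pi(x)$. The element $y$ permutes these lines as it permutes the characters. By \eqref{pi} it acts on the line of a $y$-fixed $\wchi$ as the scalar $\eps_{\wchi}(x,y)$. Hence $\Sigma/|L|$ is the right-hand side of the stated formula.

On the other hand, the orthogonality relations for $\wG/G$ give
\[\sum_{x\in L\si}P_x(a)=\frac1{|G|}\sum_{u\in G}\si(u)au\inv,\qquad
\sum_{y\in L\tau}y(g)=\begin{cases}|L|\,\tau(g)&\text{if }g\in G,\\ 0&\text{if }g\in\wG\setminus G.\end{cases}\]
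Computing the trace in the basis $\wG$, we get
\[\frac{\Sigma}{|L|}=\frac1{|G|}\,\bigl|\{(g,u)\in G\times G\mid\tau(\si(u)gu\inv)=g\}\bigr|.\]
The last equation says that $g\inv\si$ commutes with $\tau(u)\tau$. So $\Sigma/|L|=T(F,\si,\tau)$.
\end{proof}

\section{Graph automorphisms and invariant characters}\label{sec4}

The goal of this section is Proposition~\ref{graph}, on a single graph automorphism. We begin with the groups $\SL_n(q)$, where \eqref{star} can be proved directly.

\subsection{Linear groups}

Let $U$ be the group of upper unitriangular matrices in $\GL_n(q)$, and let $\psi$ be a nontrivial additive character of $\FF_q$ that factors through the trace to $\FF_p$. A composition $\mu$ of $n$ divides $\{1,\dots,n\}$ into consecutive blocks. It defines a linear character $\psi_\mu(u)=\prod_i\psi(u_{i,i+1})$ of $U$, where $i$ runs over the indices in the same block as $i+1$. We use two classical facts.
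\begin{itemize}
\item (Zelevinsky \cite[\S12]{Ze81}) Every irreducible character of $\GL_n(q)$ has multiplicity one in $\Ind_U^{\GL_n(q)}\psi_\mu$ for some $\mu$.
\item (Howlett--Lehrer \cite{HL94}, \cite[Thm~3.10]{CE04}) Let $R$, $R'$ be the unipotent radicals of two parabolic subgroups of $G$ with a common Levi complement, and let $e_R$, $e_{R'}$ be their averaging idempotents. Then right multiplication by $e_R$ is a bijection $\CC Ge_{R'}\to\CC Ge_R$.
\end{itemize}

\begin{prop}\label{SL}
The group $G=\SL_n(q)$ satisfies \eqref{star}.
\end{prop}
\begin{proof}
We use the standard pinning. The abelian group $E(G)$ is generated by $F_p$ and the graph automorphism $\gamma$, which is trivial if $n=2$. Let $e_\mu\in\CC U$ be the idempotent of $\psi_\mu$. Then $e_\mu=e_Rf$, where $R$ is the unipotent radical of the standard parabolic subgroup of type $\mu$, and $f$ is the idempotent of the restriction of $\psi_\mu$ to the block diagonal matrices in $U$. We have $F_p(e_\mu)=e_\mu$ and $\gamma(e_\mu)=e_{\mu'}$, where $\mu'$ is $\mu$ reversed.

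Let $w$ be the permutation matrix that carries the blocks of $\mu'$ to those of $\mu$, reversing the order of the blocks and keeping the order within each block. If $\det w\neq1$, then some block has odd size, and we multiply it by $-1$. Now $w\in\SL_n(p)$ and $we_{\mu'}w\inv=e_{R'}f$, where $R'$ is the radical opposite to $R$. By the Howlett--Lehrer theorem, and since $f$ commutes with $e_R$ and $e_{R'}$, the maps
\[a\mapsto F_p(a)\qquad\text{and}\qquad a\mapsto\gamma(a)w\inv e_R\]
are linear bijections of $\CC Ge_\mu$. They commute, because $F_p$ commutes with $\gamma$ and fixes $w$ and $e_R$. Taking products, we get pairwise commuting bijections $\theta_d$ of $\CC Ge_\mu$, for $d\in E(G)$, with $\theta_d(ga)=d(g)\theta_d(a)$ for all $g\in G$.

Let $\cO$ be a $\wG$-orbit, that is, a $\GL_n(q)$-orbit, and let $D=E(G)_\cO$. By Zelevinsky's theorem and Frobenius reciprocity, we can choose $\mu$ so that exactly one $\chi\in\cO$ occurs in $\CC Ge_\mu$, and with multiplicity one. The submodule $W$ affording $\chi$ is then stable under $\theta_d$ for all $d\in D$. Write $D$ as a direct product of cyclic groups $\spa{d_i}$ of orders $n_i$. By Schur's lemma we can rescale $\theta_{d_i}$ so that $\theta_{d_i}^{n_i}$ is the identity on $W$. This makes $W$ a module for $G\rtimes D$.
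\end{proof}

\subsection{Centralizers in orthogonal groups}

Let $q$ be odd, let $V$ be a non-degenerate quadratic space of even dimension over $\FF_q$, and let $\overline V=V\otimes\FF$. We write $\CSO(V)$ for the group of proper similitudes of $V$, that is, the rational points of the identity component of the similitude group of $\overline V$.

We recall the normal form of an isometry $g\in\Or(V)$, see \cite[\S2.6]{Wa63} or \cite[\S3]{Mi69}. The space $V$ is an orthogonal sum of $g$-stable subspaces, each of one of the following kinds:
\begin{enumerate}
\item[(i)] a subspace on which $g$ has no eigenvalue $\pm1$;
\item[(ii)] a single Jordan block of odd size with eigenvalue $\pm1$;
\item[(iii)] a direct sum of two $g$-stable totally isotropic subspaces.
\end{enumerate}

\begin{lem}\label{orth}
Every $g\in\Or(V)$ commutes with an element of $\Or(V)\setminus\SO(V)$, or with an element of $\CSO(V)$ whose multiplier is a non-square.
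\end{lem}
\begin{proof}
If there is a summand of kind (ii), take the map that is $-1$ on this summand and $1$ on the others.

Otherwise $\overline V=W\oplus W'$ with $g$-stable totally isotropic subspaces $W$ and $W'$. Indeed, a summand of kind (i) splits in this way over $\FF$, by separating the generalized eigenspaces for $a$ and $a\inv$. Let $\bC$ be the identity component of the centralizer of $g$ in the similitude group of $\overline V$. It is defined over $\FF_q$. Let $m\colon\bC\to\FF^\times$ be the multiplier. For $a\in\FF^\times$ let $\nu(a)$ act as $a$ on $W$ and as $1$ on $W'$. Then $\nu(a)\in\bC$ and $m(\nu(a))=a$. So $m$ is surjective, and its kernel is connected, being the image of $\bC$ under $c\mapsto c\,\nu(m(c))\inv$. By Lang's theorem $m$ maps $\bC(\FF_q)\leq\CSO(V)$ onto $\FF_q^\times$.
\end{proof}

\subsection{Invariant characters in stable orbits}

Recall the element $F_1$ fixed after Lemma~\ref{F1}.

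\begin{prop}\label{graph}
Let $F=F_1^k$ with $k\geq1$, and let $\kappa\in\Gamma$. Then every $\kappa$-stable $\wG$-orbit $\cO\subseteq\Irr(G)$ contains a $\kappa$-invariant character.
\end{prop}
\begin{proof}
We may assume $\kappa\neq1$, and by Proposition~\ref{SL} that $\bG$ is not of type $\mathrm A$. Then $F$ acts trivially on $Z$, and $Z$ acts transitively on $\cO$ through \eqref{diag}. Let $\chi\in\cO$. It suffices to show that
\begin{equation}\label{cobound}
\kappa.\chi=d.\chi\qquad\text{for some }d\in[Z,\kappa],
\end{equation}
since for $d=z\kappa(z)\inv$ the character $z.\chi$ is then $\kappa$-invariant. This is clear if $\kappa$ fixes no nontrivial element of $Z$, as then $[Z,\kappa]=Z$. That covers type $\mathrm E_6$, triality, and type $\mathrm D$ for $p=2$.

There remains type $\mathrm D_l$ with $p$ odd and $\kappa$ of order $2$. Here $[Z,\kappa]=\spa{h_0}$ has order $2$. We have $\bG/\spa{h_0}=\SO(\overline V)$, where $F$ comes from a quadratic space $V$ over $\FF_q$, $q=p^k$, and $\kappa$ is conjugation by a reflection $r\in\Or(V)$. The characters in $\cO$ all lie over one character of $Z=Z^F$. This character is $\kappa$-invariant, so it is trivial on $h_0$. Thus $\cO$ is a $\CSO(V)$-orbit of characters of $\Omega=G/\spa{h_0}\leq\SO(V)$.

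Let $\xi$ be the sum of the $\SO(V)$-orbit of $\chi$, and let $t\in\CSO(V)$ have non-square multiplier. Write $\xi^r$ and $\xi^t$ for the conjugates of $\xi$ by $r$ and $t$. They depend only on the cosets $\SO(V)r$ and $\FF_q^\times\SO(V)t$. So Lemma~\ref{orth} shows that
\[\xi^r(g)=\xi(g)\quad\text{or}\quad\xi^t(g)=\xi(g),\qquad\text{for each }g\in\Omega.\]
Now $\cO$ is $r$-stable and $\FF_q^\times\SO(V)$ has index $2$ in $\CSO(V)$, so $\xi^r\in\{\xi,\xi^t\}$. If $\xi^r=\xi^t$, then both alternatives above read $\xi^r(g)=\xi(g)$. Hence $\xi^r=\xi$ in any case, and $\kappa.\chi$ is $\SO(V)$-conjugate to $\chi$. An element of $\SO(V)$ lifts to some $h\in\bG$ with $h\inv F(h)\in\spa{h_0}$, so this gives \eqref{cobound}.
\end{proof}

\section{Extending characters}\label{sec5}

\subsection{The commutators are trivial}

We keep the notation of \ref{trace}.

\begin{thm}\label{comm}
Let $F\in\EE$ have positive degree and let $\wchi\in\Irr(\wG)$. Then $\eps_{\wchi}(x,y)=1$ for all commuting $x,y\in L\rtimes\EE^F$ that fix $\wchi$.
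\end{thm}
\begin{proof}
By Proposition~\ref{formula}, $|L|\,T(F,\si,\tau)$ is a sum of $|L|\,N(F,\si,\tau)$ roots of unity, and each $\eps_{\wchi}(x,y)$ occurs in one of these sums. So it suffices to prove that $T=N$ on all admissible triples. By Proposition~\ref{invariance} we are free to change the basis.

Let $\rho\colon\ZZ^3\to\EE$ be given by an admissible triple. Choose a basis such that $e_2,e_3$ span the kernel of $\deg\circ\rho$ and $\deg\rho(e_1)>0$. Then $\rho(e_2)$ and $\rho(e_3)$ generate an abelian, hence cyclic, subgroup of $\Gamma$. We can therefore choose $e_2,e_3$ with $\rho(e_3)=1$. Put $\kappa=\rho(e_2)$. If $\kappa\neq1$, then $\Cent_\Gamma(\kappa)=\spa\kappa$, so $\rho(e_1)\in F_1^k\spa\kappa$ for some $k\geq1$. Adding a multiple of $e_2$ to $e_1$, we get $\rho(e_1)=F_1^k$.

We may thus assume that the triple is $(F,\kappa,1)$, where $\kappa=1$ or $F=F_1^k$. In either case every $\kappa$-stable $\wG$-orbit $\cO\subseteq\Irr(G)$ contains a $\kappa$-invariant character, by Proposition~\ref{graph}.

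By its definition, $T(F,\kappa,1)$ is the number of $\kappa$-stable conjugacy classes of $G$. Brauer's permutation lemma gives
\[T(F,\kappa,1)=|\Irr(G)^{\spa\kappa}|=\sum_\cO|\cO^{\spa\kappa}|,\]
where $\cO$ runs over the $\kappa$-stable $\wG$-orbits.

Next, $|L|\,N(F,\kappa,1)$ counts the triples $(\wchi,x,y)$ in which $x\in L\kappa$ and $y\in L^{\spa\kappa}$ both fix $\wchi$. Only the characters $\wchi$ lying over a $\kappa$-stable orbit $\cO$ contribute. For a given $\cO$ there are $|L:L_{\wchi}|$ of them, all with the same stabilizer in $L$. Each allows $|L_{\wchi}|$ choices of $x$ and $|(L_{\wchi})^{\spa\kappa}|$ choices of $y$. Hence
\[N(F,\kappa,1)=\sum_\cO|(L_{\wchi})^{\spa\kappa}|.\]

Finally, let $\chi\in\cO$ be $\kappa$-invariant. Then $\cO\cong\wG/\wG_\chi$ as $\spa\kappa$-sets, and $L_{\wchi}$ is the dual of $\wG/\wG_\chi$ by Theorem~\ref{multfree}. An automorphism of a finite abelian group has as many fixed points on the group as on its dual. So the two sums agree term by term.
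\end{proof}

To pass from commutators to linear representations we use the following lemma of Bogomolov \cite{Bo88}, whose proof we include.

\begin{lem}\label{bog}
Let $S$ be a finite group with an abelian normal subgroup $A$ such that $S/A$ has cyclic Sylow subgroups. Let $\pi$ be a projective representation of $S$ such that $\pi(x)$ and $\pi(y)$ commute whenever $x$ and $y$ do. Then $\pi$ can be rescaled to a linear representation.
\end{lem}
\begin{proof}
A class in $\mathrm H^2(S,\CC^\times)$ vanishes if it vanishes on all Sylow subgroups, so we may assume that $S/A$ is cyclic. Let $\widehat S$ be the central extension of $S$ by $\CC^\times$ defined by $\pi$. By assumption, two elements of $\widehat S$ commute as soon as their images in $S$ do. In particular the preimage $\widehat A$ of $A$ is abelian. Let $x$ generate $\widehat S$ modulo $\widehat A$. Then $a\mapsto[x,a]$ is an endomorphism of $\widehat A$ with image $[\widehat S,\widehat S]$. If $[x,a]\in\CC^\times$, then the images of $x$ and $a$ commute, so $[x,a]=1$. Hence $\CC^\times$ embeds in the abelianization of $\widehat S$. As $\CC^\times$ is divisible, the extension splits.
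\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}

We prove \eqref{star}. By Proposition~\ref{SL} we may assume that $G$ is not $\SL_n(q)$. Let $\cO$ be a $\wG$-orbit in $\Irr(G)$ and $D=E(G)_\cO$. Let $\wchi\in\Irr(\wG)$ lie over $\cO$, afforded by $\varrho$ on $V$. Let $S$ be the stabilizer of $\wchi$ in $L\rtimes E(G)$ and $M=S\cap L=L_{\wchi}$, so that $S/M\cong D$.

Since $F$ acts trivially on $\CC\wG$, formula \eqref{pi} defines a projective representation $\pi$ of $S$ on $V$. If two elements of $S$ commute, then so do their lifts to $L\rtimes\EE^F$, because the commutator of the lifts is a power of $F$ of degree $0$. By Theorem~\ref{comm}, $\pi$ satisfies the hypothesis of Lemma~\ref{bog}.

We check that $S$ has a subgroup $A$ as in that lemma. If $G$ is a unitary group, then $E(G)$ is cyclic and we take $A=M$. Otherwise $\bG$ is not of type $\mathrm A$. Let $A$ consist of the elements of $S$ whose image in $E(G)$ is a power of $F_1$. It is normal in $S$, and $S/A$ is a section of $\Gamma$, so it has cyclic Sylow subgroups. The elements of $M$ are trivial on $\Z(\wbG)^F$, where $\wchi$ does not vanish. By \eqref{diag} they are characters of $Z/[Z,F]$, and by Lemma~\ref{F1} they are fixed by $F_1$. Thus $M$ is central in $A$. As $A/M$ is cyclic, $A$ is abelian.

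By Lemma~\ref{bog} we may now assume that $\pi$ is a linear representation of $S$. For $b\in M$ and $g\in\wG$, formula \eqref{pi} gives
\[\varrho(g)\pi(b)\varrho(g)\inv=b(g)\pi(b).\]
So the $\pi(b)$ lie in $\End_G(V)$. They are linearly independent, being eigenvectors of $\wG$ for distinct characters. By Frobenius reciprocity, $\dim\End_G(V)=\sum_{b\in L}\langle b\wchi,\wchi\rangle=|M|$. Hence $\pi$ induces an isomorphism $\CC M\cong\End_G(V)$. The averaging idempotent of $M$ is therefore a primitive idempotent of $\End_G(V)$, and its image $W=V^M$ is an irreducible $G$-module. Its character $\chi$ belongs to $\cO$.

The group $S/M\cong D$ acts on $W$ through $\pi$. An element $b\si\in S$, with $b\in L$ and $\si\in D$, acts on $G$ as $\si$. So by \eqref{pi} the actions of $G$ and $D$ make $W$ a module for $G\rtimes D$. Thus $\chi$ extends to $G\rtimes D$, which proves \eqref{star} and Theorem~\ref{thmA}.\qed

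{\small
\begin{thebibliography}{GLS98}

\bibitem[AM26]{AM26} P.~Arote and M.~Mishra, Pinned Jordan decomposition and Harish-Chandra induction for finite reductive groups. arXiv:2605.03036.

\bibitem[Bo88]{Bo88} F.~A.~Bogomolov, The Brauer group of quotient spaces by linear group actions. \emph{Math. USSR-Izv.} 30 (1988), 455--485.

\bibitem[CE04]{CE04} M.~Cabanes and M.~Enguehard, \emph{Representation Theory of Finite Reductive Groups}. Cambridge University Press, 2004.

\bibitem[CS13]{CS13} M.~Cabanes and B.~Sp\"ath, Equivariance and extendibility in finite reductive groups with connected center. \emph{Math. Z.} 275 (2013), 689--713.

\bibitem[CS17a]{CS17a} M.~Cabanes and B.~Sp\"ath, Equivariant character correspondences and inductive McKay condition for type A. \emph{J. Reine Angew. Math.} 728 (2017), 153--194.

\bibitem[CS17b]{CS17b} M.~Cabanes and B.~Sp\"ath, Inductive McKay condition for finite simple groups of type C. \emph{Represent. Theory} 21 (2017), 61--81.

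\bibitem[CS19]{CS19} M.~Cabanes and B.~Sp\"ath, Descent equalities and the inductive McKay condition for types B and E. \emph{Adv. Math.} 356 (2019), 106820.

\bibitem[CS24]{CS24} M.~Cabanes and B.~Sp\"ath, On semisimple classes and component groups in type D. \emph{Vietnam J. Math.} 52 (2024).

\bibitem[CS26]{CS26} M.~Cabanes and B.~Sp\"ath, The McKay Conjecture on character degrees. \emph{Ann. of Math.} 203 (2026).

\bibitem[DM90]{DM90} F.~Digne and J.~Michel, On Lusztig's parametrization of characters of finite groups of Lie type. \emph{Ast\'erisque} 181--182 (1990), 113--156.

\bibitem[DW90]{DW90} R.~Dijkgraaf and E.~Witten, Topological gauge theories and group cohomology. \emph{Comm. Math. Phys.} 129 (1990), 393--429.

\bibitem[FW26]{FW26} Z.~Feng and L.~Wu, The Brauer $A(\infty)$ condition and Navarro's conjecture on Brauer characters under coprime actions. arXiv:2609.26441.

\bibitem[GM20]{GM20} M.~Geck and G.~Malle, \emph{The Character Theory of Finite Groups of Lie Type: A Guided Tour}. Cambridge University Press, 2020.

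\bibitem[GLS98]{GLS98} D.~Gorenstein, R.~Lyons and R.~Solomon, \emph{The Classification of the Finite Simple Groups, Number 3}. American Mathematical Society, 1998.

\bibitem[HL94]{HL94} R.~B.~Howlett and G.~I.~Lehrer, On Harish-Chandra induction and restriction for modules of Levi subgroups. \emph{J. Algebra} 165 (1994), 172--183.

\bibitem[Is76]{Is76} I.~M.~Isaacs, \emph{Character Theory of Finite Groups}. Academic Press, 1976.

\bibitem[Lu88]{Lu88} G.~Lusztig, On the representations of reductive groups with disconnected centre. \emph{Ast\'erisque} 168 (1988), 157--166.

\bibitem[Lu08]{Lu08} G.~Lusztig, Irreducible representations of finite spin groups. \emph{Represent. Theory} 12 (2008), 1--36.

\bibitem[LY20]{LY20} G.~Lusztig and Z.~Yun, Endoscopy for Hecke categories, character sheaves and representations. \emph{Forum Math. Pi} 8 (2020), e12.

\bibitem[Ma17]{Ma17} G.~Malle, Cuspidal characters and automorphisms. \emph{Adv. Math.} 320 (2017), 887--903.

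\bibitem[Mi69]{Mi69} J.~Milnor, On isometries of inner product spaces. \emph{Invent. Math.} 8 (1969), 83--97.

\bibitem[Sh76]{Sh76} T.~Shintani, Two remarks on irreducible characters of finite general linear groups. \emph{J. Math. Soc. Japan} 28 (1976), 396--414.

\bibitem[So25]{So25} M.~Solleveld, Endoscopy for representations of disconnected reductive groups over finite fields. arXiv:2507.16304.

\bibitem[Sp12]{Sp12} B.~Sp\"ath, Inductive McKay condition in defining characteristic. \emph{Bull. Lond. Math. Soc.} 44 (2012), 426--438.

\bibitem[Sp23]{Sp23} B.~Sp\"ath, Extensions of characters in type D and the inductive McKay condition, I. \emph{Nagoya Math. J.} 252 (2023). arXiv:2109.08230.

\bibitem[Sp25]{Sp25} B.~Sp\"ath, Extensions of characters in type D and the inductive McKay condition, II. \emph{Invent. Math.} (2025). arXiv:2304.07373.

\bibitem[Wa63]{Wa63} G.~E.~Wall, On the conjugacy classes in the unitary, symplectic and orthogonal groups. \emph{J. Austral. Math. Soc.} 3 (1963), 1--62.

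\bibitem[Ze81]{Ze81} A.~V.~Zelevinsky, \emph{Representations of Finite Classical Groups: A Hopf Algebra Approach}. Lecture Notes in Math. 869, Springer, 1981.

\end{thebibliography}
}
\end{document}
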